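# Torsion growth for non-uniform arithmetic groups of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergeron and Venkatesh proved that torsion in the cohomology of a cocompact arithmetic group of deficiency one, with strongly acyclic coefficients, grows exponentially in congruence towers. Non-cocompact versions were known only in $\mathbb Q$-rank one. We prove exponential growth for principal congruence towers in every $\mathbb Q$-rank, and the exact limit formula along a set of levels of density one. For $\mathrm{SL}_3(\mathbb Z)$ we prove the conjectured asymptotic in each degree and for all levels, with a power saving.

## 1. Introduction

### 1.1 Results

Let $G\subset \mathrm{GL}_n$ be a connected, simply connected, almost $\mathbb Q$-simple group of $\mathbb Q$-rank $r\ge1$. Let $K\subset G(\mathbb R)$ be maximal compact, $X=G(\mathbb R)/K$, and $m=\dim X$. We assume that the deficiency $\operatorname{rank}_{\mathbb C}G-\operatorname{rank}K$ is $1$, so $m$ is odd. Examples are $\mathrm{SL}_3$, $\mathrm{SL}_4$, and $\mathrm{SL}_2$ over a number field with one complex place.

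Let $\Gamma$ have finite index in $G(\mathbb Q)\cap \mathrm{GL}_n(\mathbb Z)$. For $N\ge3$ put
$$\Gamma(N)=\{\gamma\in\Gamma:\gamma\equiv1 \bmod N\},\qquad G_N=\Gamma/\Gamma(N),\qquad I_N=|G_N|.$$

Let $M$ be a $\Gamma$-stable lattice in a nonzero $\mathbb Q$-representation $V$ of $G$. We assume that $V$ is *strongly acyclic*: no irreducible constituent of $V_{\mathbb C}$ is isomorphic to its twist by the Cartan involution. Such $V$ always exist [BV, §8]. The $L^2$-torsion density $t^{(2)}$ of $(X,V)$, recalled in §5, satisfies $(-1)^{(m-1)/2}t^{(2)}>0$ [BV, Prop. 5.2]. The Bergeron–Venkatesh constant is
$$c_M=|t^{(2)}|\,\operatorname{vol}(\Gamma(N)\backslash X)/I_N>0,$$
which is independent of $N$.

**Theorem A.** *Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$ and let $V$ be irreducible and not self-dual; for example, $M=\mathbb Z^3$. There is $\eta>0$ such that, for all $N\geq 3$,*
$$\frac{\log|H^q(\Gamma(N);M)_{\rm tors}|}{I_N}=\begin{cases}c_M+O(N^{-\eta}),&q=3,\\ O(N^{-\eta}),&q\ne3.\end{cases}$$

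**Theorem B.** *For every $G,\Gamma,M$ as above there is $\kappa<1$ such that*
$$\sum_q(-1)^{q+\frac{m+1}2}\,\frac{\log|H^q(\Gamma(N);M)_{\rm tors}|}{I_N}=c_M+O(\kappa^{\omega(N)}),$$
*where $\omega(N)$ is the number of distinct primes dividing $N$. In particular, the left side tends to $c_M$ along $N=k!$, and along a set of integers of density one.*

**Theorem C.** *For every sequence $N_1\mid N_2\mid\cdots$ tending to infinity,*
$$\liminf_{i\to\infty}\ \frac1{I_{N_i}}\sum_q\log|H^q(\Gamma(N_i);M)_{\rm tors}|>0 .$$

Torsion in degrees $q\le r$ is negligible (Proposition 3.3), and cohomology vanishes above degree $m-r$ [BS]. So, as $\omega(N)\to\infty$, Theorem B gives $\log|H^2_{\rm tors}|\sim c_MI_N$ for Bianchi groups, and $\liminf\log|H^5_{\rm tors}|/I_N\ge c_M$ for $\mathrm{SL}_4(\mathbb Z)$. These are the predicted degrees.

We do not treat trivial coefficients or non-principal congruence subgroups. Outside Theorem A, we do not obtain the exact limit when $\omega(N)$ stays bounded.

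### 1.2 Previous results

Bergeron and Venkatesh [BV] proved the alternating limit formula for cocompact $\Gamma$ and conjectured the limit in each degree. Ash, Gunnells, McConnell and Yasaki [AGMY] extended the conjecture to non-cocompact groups.

In $\mathbb Q$-rank one, exponential growth was proved by Pfaff [Pf] and Raimbault (see [Ra]) for certain sequences in Bianchi groups. Müller and Rochon proved it for hyperbolic manifolds [MR1] and for $\mathrm{SL}_2$ over certain number fields [MR2]. Berland [Be] obtained error terms when the rational cohomology vanishes. When it does not vanish, regulators have obstructed the exact limit even for Bianchi groups, where [Ra] proves the sharp upper bound.

In higher $\mathbb Q$-rank, Matz and Müller [MM] proved a limit formula for a regularized analytic torsion. No Cheeger–Müller theorem connects it to cohomology; see [Be, §1]. Abért, Bergeron, Frączyk and Gaboriau [ABFG] proved subexponential growth in low degrees. To my knowledge, exponential growth in a principal congruence tower was not known for any lattice of $\mathbb Q$-rank at least two.

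### 1.3 Method

We start from the idea of Albin, Rochon and Sher [ARS]. They reach a cusped manifold through a degenerating family of compact manifolds, to which the Cheeger–Müller theorem applies. Small eigenvalues are ruled out if the coefficients are *acyclic on the collapsing fibres*.

Our fibres are nilmanifolds, on which $V$ is never acyclic. However, the $\Gamma$-module $V\otimes\mathbb Q[G_N]$ comes close in two ways.

1. It is acyclic on the fibres modulo operators of rank $O(I_N/N)$. This controls the product of the small eigenvalues (§§3–4).
2. Its cuspidal part is exactly acyclic on the fibres. This controls the regulators (§6).

Both facts hold in any $\mathbb Q$-rank. The first is related to the rebuilding of [ABFG], and the second to the simple trace formula. Truncation was used in rank one in [LS, Ra]. For $\mathrm{SL}_3$ we bound the remaining regulator with explicit cycles, in the spirit of [BSV].

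**Conventions.** The constants $C,c,\eta>0$ are independent of $N$ and may change from line to line. We may assume $N$ large. Put
$$B_N=I_N(\log N)/N,\qquad b_q=\dim H^q(\Gamma(N);V).$$
The letter $P$ denotes a proper $\mathbb Q$-parabolic subgroup, with unipotent radical $U_P$ and $\mathfrak u_P=\operatorname{Lie}U_P$.

Give $V_{\mathbb R}$ an admissible inner product for which $M$ has covolume one. Give the flat bundle $X\times V_{\mathbb R}$ the metric $\|v\|_{gK}=\|g^{-1}v\|$. By Kuga's lemma and the Casimir inequality [BV, Lemma 4.1], which holds for all unitary representations, there is $\lambda_0>0$ such that
$$\Delta\ge\lambda_0\quad\text{on $V$-valued $L^2$-forms on $X$ and on every }\Gamma(N)\backslash X.\tag{1}$$

## 2. A smooth exhaustion

Let $o=K\in X$. The following is a smoothed form of the exhaustion in [Le].

**Lemma 2.1.** *There is a smooth $\Gamma$-invariant function $f:X\to\mathbb R$ with the following properties.*

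(a) *Its covariant derivatives of each positive order are bounded, and $|\nabla f|\ge c$ on $\{f\ge-2\}$.*

(b) *For $R\ge0$, the set $X_R=\{f\le R\}$ lies within distance $C(1+R)$ of $\Gamma o$, and $\operatorname{vol}(\Gamma\backslash\{f\ge R\})\le Ce^{-cR}$.*

*Proof.* Fix a minimal $\mathbb Q$-parabolic $P_0$ and a maximal $\mathbb Q$-split torus in it. We may assume that the Lie algebra $\mathfrak a$ of the torus is orthogonal to $\operatorname{Lie}K$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, and let $P_i\supset P_0$ be the maximal parabolic whose unipotent radical contains the root $\alpha_i$. Define $H_0\in\mathfrak a$ by $\alpha_j(H_0)=1$ for all $j$.

Fix a $\Gamma$-stable lattice in $\mathfrak g$ and a $K$-invariant norm on $\bigwedge\mathfrak g$. For $P$ conjugate to $P_i$, let $v_P$ be a primitive integral vector in $\bigwedge^{\rm top}\mathfrak u_P$, and set
$$\beta_P(go)=-c_i\log\|g^{-1}v_P\|.$$
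Here $c_i>0$ is chosen so that $\varpi_i:=c_i\cdot(\text{weight of }v_{P_i})$ satisfies $\varpi_i(H_0)=1$.

This family of functions is $\Gamma$-equivariant. Their derivatives are uniformly bounded, because $P(\mathbb R)$ is transitive on $X$ and changes $\beta_P$ by constants. For the maximal parabolics containing a given minimal one, the gradients are independent and have the same Gram matrix as the $\varpi_i$. Locally, only finitely many $\beta_P$ exceed any given bound. Put $\beta=\max_P\beta_P$.

*Claim: if $\beta(x)$ is large, all $P$ with $\beta_P(x)\ge\beta(x)-1$ contain a common minimal $\mathbb Q$-parabolic.*

By reduction theory, $x$ is within bounded distance of a point $\gamma\xi e^Ho$. Here $\gamma\in\Gamma$, $\xi$ lies in a fixed finite subset of $G(\mathbb Q)$, and all $\alpha_j(H)\ge0$. Translation by $\gamma\xi$ permutes the $\beta_P$ up to bounded errors. So we may take $x=e^Ho$, after replacing $1$ by a larger constant in the claim.

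We have $\beta_{P_i}(x)=\varpi_i(H)+O(1)$. If $P\neq P_i$ is conjugate to $P_i$, then $v_P$ lies in the representation generated by $v_{P_i}$ but not on its highest weight line. Being integral, it has a component of norm at least $c$ in a weight that is lower by at least $\alpha_i$. Hence
$$\beta_P(x)\le\varpi_i(H)-c_i\alpha_i(H)+C.\tag{2}$$
Thus $\beta(x)=t+O(1)$, where $t=\max_i\varpi_i(H)\asymp|H|$.

Write $\alpha_i=\sum_j a_{ij}\varpi_j$. Then $a_{ij}\le0$ for $j\ne i$, and $\sum_ja_{ij}=1$. So $\varpi_i(H)\ge t-C$ implies $\alpha_i(H)\ge t-C'$. For large $t$, (2) shows that only the $P_i$ can be nearly maximal. This proves the claim.

Choose a smooth $\psi$ that vanishes on $(-\infty,-1]$, with $\psi'>0$ on $(-1,\infty)$ and $\psi(0)=1$. Define $f$ by
$$\sum_P\psi(\beta_P-f)=1.$$
Then $f$ is smooth and $\beta\le f\le\beta+1$. Where $f$ is large, at most $r$ terms are nonzero, $\sum\psi'(\beta_P-f)\ge c$, and $\nabla f$ is a convex combination of the corresponding $\nabla\beta_P$. The remaining region is cocompact. This gives (a) after subtracting a constant from $f$.

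Part (b) follows from $f=t+O(1)$, $t\asymp|H|$, and the exponential decay in $|H|$ of the volume density on a Siegel set. ∎

The flow of $\nabla f/|\nabla f|^2$ retracts $X$ onto $X_R$. Cut off below $f=0$, it also gives an equivariant diffeomorphism $X_0\to X_R$ that distorts the Riemannian and bundle metrics by at most $e^{CR}$. Put
$$Y_N=\Gamma(N)\backslash X_0,\qquad W=f^{-1}[-1,0],\qquad W_N=\Gamma(N)\backslash W.$$
Then $Y_N$ is a compact classifying space for $\Gamma(N)$, and $W_N$ is a collar of its boundary.

Let $\partial_N$ be the Borel–Serre boundary of $\Gamma(N)\backslash X$. For any $\Gamma$-module $A$ we have $H^*(W_N;A)\cong H^*(\partial_N;A)$, compatibly with restriction from $\Gamma(N)$. Indeed, both are the direct limit of the cohomology of complements of compact sets in $\Gamma(N)\backslash X$. The covering of the boundary by closed faces [BS] gives a $G_N$-equivariant spectral sequence
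$$E_1=\bigoplus_{P\bmod\Gamma(N)}H^*(\Gamma(N)\cap P;A)\ \Longrightarrow\ H^*(\partial_N;A).\tag{3}$$

Fix $\Gamma$-invariant smooth triangulations of $X_0$ and $W$ [Il], and give simplicial cochains their $\ell^2$-norms. On $L^2$-forms, $d$ has its maximal domain. This corresponds to absolute boundary conditions.

**Lemma 2.2.** *On $Y_N$ and on $W_N$ there are linear maps $\mathsf I,\mathsf J,\mathsf H$, bounded independently of $N$, such that*
$$\varphi=\mathsf J\mathsf I\varphi+d\mathsf H\varphi$$
*for every closed $L^2$-form $\varphi$. Here $\mathsf I\varphi$ is a cocycle, and $\mathsf J$ is a chain map from cochains to forms inducing the de Rham isomorphism.*

*Proof.* Apply Weil's Čech–de Rham argument to the cover by open stars. Each intersection is a star, so it is bi-Lipschitz to a ball and has an $L^2$-bounded Poincaré homotopy [IL]. The Čech homotopy uses the barycentric coordinates, which are Lipschitz. There are finitely many $\Gamma$-orbits of stars, so all bounds are uniform. ∎

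## 3. Acyclicity at infinity modulo small rank

Let $F_N=\mathbb Z[G_N]\otimes M$, with the diagonal $\Gamma$-action. Give it the norm in which the basis coming from $G_N$ and a fixed basis of $M$ is orthonormal. By Shapiro's lemma, (co)homology of $\Gamma(N)$ with coefficients $M$ is that of $\Gamma$ with coefficients $F_N$.

Let $\mathcal R$ be the ring of sequences $(T_N)$, with $T_N\in\operatorname{End}_{\mathbb Z}F_N$, such that $\|T_N\|\le N^C$ for some $C$. The sequences with $\operatorname{rank}T_N=O(I_N/N)$ form a two-sided ideal $\mathcal I$. Put $\mathcal A=\mathcal R/\mathcal I$. There is a ring map $\mathbb Z\Gamma\to\mathcal R$. A subscript $\mathbb Q$ denotes $\otimes\mathbb Q$.

**Lemma 3.1.** *If $u\in\Gamma$ is unipotent and $u\ne1$, then $1-u$ is invertible in $\mathcal A$. Consequently, for $\Gamma'$ of finite index in $\Gamma$, all homology and cohomology of $\Gamma'\cap P$ with coefficients $\mathcal A$ or $\mathcal A_{\mathbb Q}$ vanishes.*

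*Proof.* Let $\ell$ be the order of $u$ in $G_N$. The binomial theorem gives $\ell\le n!N$. Let $(u-1)^j$ be the last nonzero power of $u-1$. Multiplying $u^\ell-1$ by $(u-1)^{j-1}$ gives $\ell(u-1)^j\equiv0\bmod N$. So $\ell\asymp N$.

The element $u$ permutes the blocks $[g]\otimes M$ in cycles of length $\ell$. Let $u'$ agree with $u$, except that it kills one block in each cycle. Then $u-u'\in\mathcal I$ and $u'^\ell=0$. Powers of $u$ grow polynomially on $M$, so
$$(1-u')^{-1}=\sum_{i<\ell}u'^{\,i}\in\mathcal R .$$

For the second assertion, choose $u\neq1$ central in $\Gamma'\cap U_P$. Then $1-u$ acts on the (co)homology of this group both invertibly and as zero. Now apply Hochschild–Serre to $\Gamma'\cap U_P\lhd\Gamma'\cap P$. ∎

The modules $C_q(W;\mathbb Q)$ are finitely generated and projective over $\mathbb Q\Gamma$, since stabilizers are finite. Hence
$$C^q(W_N;V)=\operatorname{Hom}_\Gamma(C_q(W;\mathbb Q),F_{N,\mathbb Q})$$
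is the image of a fixed idempotent matrix over $\mathbb Q\Gamma$, acting on a fixed power of $F_{N,\mathbb Q}$. The resulting norm is uniformly equivalent to the $\ell^2$-norm.

**Proposition 3.2.** *On $C^*(W_N;V)$ we have $1=dh+hd+\Pi$, where $h$ is a matrix over $\mathcal R_{\mathbb Q}$ and $\Pi$ is a matrix over $\mathcal I_{\mathbb Q}$.*

*Proof.* Lemma 3.1 and (3) give $H^*(W_3;\mathcal A_{\mathbb Q})=0$. Taking $G_3$-invariants shows that $\operatorname{Hom}_\Gamma(C_*(W;\mathbb Q),\mathcal A_{\mathbb Q})$ is acyclic. It is a bounded complex of finitely generated projective right $\mathcal A_{\mathbb Q}$-modules, so it is contractible. Lift a contraction to $\mathcal R_{\mathbb Q}$ by projectivity, and let the lift act on $F_{N,\mathbb Q}$. ∎

The same argument gives a version with coefficients of a theorem of [ABFG].

**Proposition 3.3.** *For $q\le r$ we have $\log|H^q(\Gamma(N);M)_{\rm tors}|=O(B_N)$.*

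*Proof.* By universal coefficients, it suffices to bound $H_q(\Gamma(N);M^*)_{\rm tors}$ for $q\le r-1$. Form $F_N$ and $\mathcal A$ with $M^*$ in place of $M$.

By Lemma 3.1, the equivariant homology of the Tits building with coefficients $\mathcal A$ vanishes. The building is $(r-2)$-connected, so $H_q(\Gamma;\mathcal A)=0$ for $q\le r-1$.

Compute $H_*(\Gamma;F_N)$ by a complex $(C_*,\partial)$ coming from a free $\mathbb Z\Gamma$-resolution of finite type. Lifting a partial contraction over $\mathcal A$ gives $1=\partial h+h\partial+\Pi$ in degrees at most $r-1$, with $h$ over $\mathcal R$ and $\Pi$ over $\mathcal I$.

For a cycle $z$ we have $\Pi z=z-\partial hz$. So $z\mapsto\Pi z$ embeds $H_q$ in $C_q/\Pi\partial C_{q+1}$. The torsion in the cokernel of an integer matrix of rank $\rho$ has order dividing every $\rho\times\rho$ minor. For $\Pi\partial$, this order is at most $N^{CI_N/N}$. ∎

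## 4. Small eigenvalues

Write $s_1(T)\ge s_2(T)\ge\cdots$ for the approximation numbers of a bounded operator $T$. For compact $T$ these are its singular values. Call a sequence $T=(T_N)$ *tame* if
$$\prod_{j\le k}(1+s_j(T_N))\le N^{C(k+I_N/N)}\quad\text{for all }k.$$
We have $s_j(A+BTB')\le\|A\|+\|B\|\|B'\|s_j(T)$. So $A+BTB'$ is tame whenever $T$ is tame and $A,B,B'$ have norms at most $N^C$.

**Proposition 4.1.** *On $L^2$-forms on $Y_N$, the operator $d$ has a tame right inverse on its range. Moreover, $H^q(\Gamma(N);V)$ injects into $H^q(W_N;V)$, and $b_q=O(I_N/N)$.*

*Proof.* *Cochains on the collar.* A fixed multiple of $d\Pi$ is an integer matrix of norm at most $N^C$ and rank $O(I_N/N)$. Let $\sigma_j$ be its nonzero singular values. The product $\prod\sigma_j^2$ is a positive integer, so
$$\prod(1+\sigma_j^{-1})\le\prod(1+\sigma_j)\le N^{CI_N/N}.$$
Thus the pseudo-inverse $(d\Pi)^+$ is tame. If $y=dx$, then $y=dhy+\Pi y$ and $\Pi y=d\Pi x$. Hence
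$$T_1=h+\Pi(d\Pi)^+\Pi$$
is a tame right inverse of $d$ on coboundaries.

*Forms on the collar.* By Lemma 2.2, $T_2=\mathsf H+\mathsf JT_1\mathsf I$ is a tame right inverse of $d$ on exact forms on $W_N$.

*Forms on $Y_N$.* Let $\varphi$ be a closed form on $Y_N$ that is exact on $W_N$, and put $\xi=T_2(\varphi|_{W_N})$. Let $\chi$ be a smooth function of $f$ that equals $0$ for $f\le-2/3$ and $1$ for $f\ge-1/3$. Then
$$\varphi'=\varphi-d(\chi\xi)=(1-\chi)\varphi-d\chi\wedge\xi$$
is closed and vanishes near $\partial Y_N$. Extend it by zero to the complete manifold $\Gamma(N)\backslash X$. By (1), it has the primitive $d^*\Delta^{-1}\varphi'$ there, of norm at most $\lambda_0^{-1/2}\|\varphi'\|$. So
$$T_3\varphi=\chi\xi+(d^*\Delta^{-1}\varphi')|_{Y_N}$$
is a primitive of $\varphi$. The operator $T_3$ has the form $A+BT_2B'$ with $A,B,B'$ uniformly bounded, so it is tame.

This also proves the injectivity. Finally, $\Pi$ induces the identity on $H^q(W_N;V)$, so $b_q\le\operatorname{rank}\Pi$. ∎

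## 5. The limit formula with regulators

We use the Cheeger–Müller theorem in the following form ([Mü] for closed manifolds, [BM] with boundary).

Let $Z$ be a compact oriented Riemannian manifold of odd dimension. Let $\mathcal M$ be a local system of lattices on $Z$, with a bundle metric in which every fibre has covolume one. Assume that both metrics are products near $\partial Z$. Let $\zeta_q$ be the zeta function of the absolute Laplacian $\Delta_q$. Let $\operatorname{Reg}^q$ be the covolume of $H^q(Z;\mathcal M)/\text{torsion}$ in the harmonic forms. Then
$$\sum_q(-1)^q\big(\log\operatorname{Reg}^q-\log|H^q(Z;\mathcal M)_{\rm tors}|\big)=\tfrac12\sum_q(-1)^qq\,\zeta_q'(0)+O\big(\operatorname{rk}\mathcal M\,|\chi(\partial Z)|\big),\tag{4}$$
with an absolute implied constant. Since $\chi(\partial Z)=2\chi(Z)$, the error is $O(\sum_q\dim\ker\Delta_q)$.

Let $k_q(t)$ be the pointwise trace of the heat kernel on $V$-valued $q$-forms on $X$. Define $\zeta^{(2)}_q$ from $k_q$ by the usual Mellin transform. Then $t^{(2)}=\frac12\sum(-1)^qq\,(\zeta_q^{(2)})'(0)$.

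For Theorem C we allow a twist. Fix an integer $D\ge1$ and a Euclidean lattice $\Lambda$ of covolume one. For $D\mid N$, let $\Gamma'=\Gamma(N/D)$ act on $\Lambda$ by isometries through $\Gamma'/\Gamma(N)$. The main case is $D=1$, $\Lambda=\mathbb Z$.

A nontrivial $\gamma\in\Gamma'$ has matrix norm at least $cN$, so $d(o,\gamma o)\ge c\log N-C$. Take $R=\varepsilon\log N$ with $\varepsilon>0$ small. By Lemma 2.1(b) and normality of $\Gamma'$, every such $\gamma$ moves every point of $X_R$ by at least $R$. Put
$$Z=\Gamma'\backslash X_R,\qquad\mathcal M=M\otimes\Lambda,\qquad v=\operatorname{rk}\Lambda\cdot\operatorname{vol}(\Gamma'\backslash X)\asymp I_N.$$

On the collar $\partial X_R\times[R-1,R]$ given by the flow, use a fixed cutoff to make the Riemannian metric a product near the boundary. Pull back the bundle metric by a fixed self-map of the interval that is the identity near $R-1$ and constant near $R$. Fibre covolumes remain one. By Lemma 2.1(a), the new metrics are uniformly equivalent to the old ones, and the double of $(Z,\mathcal M)$ has bounded geometry uniformly in $N$.

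**Proposition 5.1.** *The left side of (4) equals $v\,t^{(2)}+O(I_NN^{-\eta})$.*

*Proof.* Put $\theta_q(t)=\operatorname{Tr}e^{-t\Delta_q}-vk_q(t)$ and $E=I_Ne^{-cR}$, with $c$ sufficiently small.

Around a point with $f\le R/2$, the manifold $Z$ agrees with $X$ on a ball of radius $cR$. By finite propagation speed [CGT], the pointwise heat trace at such a point is $\operatorname{rk}\Lambda\cdot k_q(t)+O(e^{-cR^2/t})$.

The region $f>R/2$ has volume $O(E)$, and so does $\partial Z$. On that region we use reflection from the double. Bounded geometry gives a uniform short-time expansion, and a uniform bound for $t\ge1$. Therefore
$$\theta_q(t)=\sum_{j=0}^ma_jt^{(j-m)/2}+O(Et^{1/2})\quad(t\le1),\qquad\theta_q(t)=O(E)\quad(1\le t\le R),$$
with all $a_j=O(E)$.

By (1), $k_q(t)\le Ce^{-\lambda_0t}$ for $t\ge1$. Hence $\operatorname{Tr}e^{-R\Delta_q}=O(E)$. In particular, $\Delta_q$ has only $O(E)$ eigenvalues below $1/R$, zero included. Splitting the Mellin transforms at $1$ and $R$ gives
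$$\zeta_q'(0)-v(\zeta_q^{(2)})'(0)=O(E\log R)+\sum_{\lambda>0}\int_R^\infty e^{-t\lambda}\frac{dt}t ,$$
where $\lambda$ runs over the eigenvalues of $\Delta_q$. The integral is at most $e^{-R\lambda}$ if $\lambda\ge1/R$, and at most $1+\log(1/\lambda)$ otherwise.

The diffeomorphism $X_0\to X_R$ has distortion at most $N^C$. So, by Proposition 4.1, $d$ has a tame right inverse on $\Gamma(N)\backslash X_R$. Composing with the projection onto $(\ker d)^\perp$ shows that the least-norm right inverse is tame. Its singular values, in degrees $q-1$ and $q$, are the numbers $\lambda^{-1/2}$ for the nonzero eigenvalues on $q$-forms. The spectrum on $Z$ is contained in $\operatorname{rk}\Lambda$ copies of this spectrum. Hence
$$\sum_{0<\lambda<1/R}\log(1/\lambda)\le C(E+I_N/N)\log N.$$
Now apply (4). ∎

## 6. Regulators

Fix a free $\mathbb Z\Gamma$-resolution of $\mathbb Z$ of finite type. It computes $H^*(\Gamma(N);M)$ by a complex $C^q\cong\mathbb Z[G_N]^{n_q}$, with $n_q$ independent of $N$. The differentials have uniformly bounded norm. They commute with right multiplication by $G_N$, which induces the usual action on $H^q:=H^q(\Gamma(N);V)$.

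Give $H^q\otimes\mathbb R$ the quotient norm. For a rational subspace $H'\subset H^q$, let $\operatorname{ht}(H')$ be the logarithm of the covolume of the integral classes in $H'$.

The resolution is homotopy equivalent over $\mathbb Q\Gamma$ to $C_*(X_0;\mathbb Q)$. Together with Lemma 2.2, this shows that the quotient norm and the harmonic norm on $Z$ differ by factors at most $N^C$. Since $b_q\log N=O(B_N)$, Proposition 5.1 becomes
$$\sum_q(-1)^{q+\frac{m+1}2}\big(\log|H^q(\Gamma(N);M)_{\rm tors}|-\operatorname{ht}(H^q)\big)=c_MI_N+O(I_NN^{-\eta}).\tag{5}$$

### 6.1 Bounds for covolumes

**Lemma 6.1.** *Let $L\subset C^q$ be a subgroup of rank $\ell$, and let $H_L\subset H^q$ be spanned by the cocycles in $L$. Let $\mu\ge 0$ be such that $\log\operatorname{covol}L'\ge\mu\operatorname{rk}L'$ for all subgroups $L'$ of $L$ and of $dL$. Then*
$$\operatorname{ht}(H_L)\le\log\operatorname{covol}L-\mu\ell+C\ell+\mu\dim H_L.$$
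*One may always take $\mu=0$. The same statement holds for the dual chain complex.*

*Proof.* Let $L_1=L\cap\ker d$, and let $L_0$ be the kernel of $L_1\to H^q$. Writing $\det'$ for the product of the nonzero singular values,
$$\operatorname{covol}L_1=\operatorname{covol}L\cdot\det{}'(d|_{L_{\mathbb R}})/\operatorname{covol}(dL),\qquad \det{}'(d|_{L_{\mathbb R}})\le C^\ell.$$
The lattice $L_1/L_0$ maps onto a finite-index subgroup of the integral classes of $H_L$, without increasing norms. So
$$\operatorname{ht}(H_L)\le\log\operatorname{covol}L_1-\log\operatorname{covol}L_0.$$
Now use $\ell=\operatorname{rk}dL+\operatorname{rk}L_0+\dim H_L$. The choice $\mu=0$ is allowed because subgroups of a standard integer lattice have covolume at least one. ∎

**Proposition 6.2.** (a) $\operatorname{ht}(H^q)\ge-CB_N$.

(b) *For every central idempotent $e\in\mathbb Q[G_N]$,*
$$\operatorname{ht}(eH^q)\le C\dim e\mathbb Q[G_N]+CB_N.$$

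*Proof.* (a) Restriction to $W_N$ is given by a fixed matrix $\rho$ over $\mathbb Q\Gamma$. By Propositions 3.2 and 4.1, the chain map $\Pi\rho$ is injective on cohomology. So its transpose is surjective on homology.

Thus $H_q(\Gamma(N);V^*)$ is spanned by cycles in the rational span of $O(I_N/N)$ independent integer vectors of norm at most $N^C$. By Hadamard's inequality and Lemma 6.1 with $\mu=0$, the integral homology lattice has covolume at most $e^{CB_N}$. The integral cohomology lattice is its dual.

(b) First let $e$ be primitive, and put $L_e=\mathbb Z[G_N]\cap e\mathbb Q[G_N]$. Define the *slope* of a lattice to be $\log\operatorname{covol}/\operatorname{rk}$. The slope $\mu$ of $L_e$ lies in $[0,\log I_N]$, because $L_e$ contains the vectors $I_Neg$ for $g\in G_N$.

Every Euclidean lattice has a unique largest sublattice of minimal slope [St]. The group $G_N\times G_N$ acts on $L_e$ by isometries, and irreducibly on $L_e\otimes\mathbb Q$. So that sublattice is $L_e$ itself. In other words, $L_e$ is semistable.

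Orthogonal sums of copies of $L_e$ are then semistable of slope $\mu$. Apply Lemma 6.1 to $L=L_e^{n_q}$, noting that $dL\subset L_e^{n_{q+1}}$. This gives
$$\operatorname{ht}(eH^q)\le C\operatorname{rk}L_e+\dim(eH^q)\log I_N.$$
For general $e$, sum over its primitive summands. The function $\operatorname{ht}$ is subadditive on direct sums, and $b_q\log I_N=O(B_N)$. ∎

### 6.2 Cuspidal representations

Call an irreducible complex representation of $G_N$ *non-cuspidal* if it has a nonzero vector fixed by $\Gamma\cap U_P$ for some $P$.

**Lemma 6.3.** *Every constituent of $H^q\otimes\mathbb C$ is non-cuspidal.*

*Proof.* The group $\Gamma\cap U_P$ acts trivially on $H^*(\Gamma(N)\cap U_P;V)=H^*(\mathfrak u_P;V)$. It also acts trivially on $(\Gamma(N)\cap P)/(\Gamma(N)\cap U_P)$. By Hochschild–Serre, it acts unipotently on $H^*(\Gamma(N)\cap P;V)$. This action factors through a finite group, so it is trivial.

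Hence the $E_1$-term of (3) is a sum of representations induced from modules on which some $\Gamma\cap U_P$ acts trivially. Conclude by Frobenius reciprocity and the injectivity in Proposition 4.1. ∎

**Lemma 6.4.** *There is $\kappa<1$ such that*
$$\sum_{\pi\ \text{non-cuspidal}}(\dim\pi)^2\le C\kappa^{\omega(N)}I_N.$$

*Proof.* There are finitely many $\Gamma$-conjugacy classes of $P$. By strong approximation, there is $p_0$ such that the following holds whenever $p>p_0$ and $p^k\,\|\,N$. The groups $G$ and $P$ have good reduction at $p$, the group $G(\mathbb Z/p^k)$ is a direct factor of $G_N$, and the image of $\Gamma\cap U_P$ contains $U_P(\mathbb Z/p^k)$.

Plancherel measure is multiplicative over direct factors. It therefore suffices to find a set of representations of $G(\mathbb Z/p^k)$, of Plancherel measure at least $c$, that have no vector fixed by any $U_P(\mathbb Z/p^k)$.

Let $T$ be an anisotropic maximal torus of $G$ over $\mathbb F_p$. It lies in no proper $\mathbb F_p$-parabolic. Let $w$ be the order of the absolute Weyl group.

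Suppose $k=1$. All but a proportion $O(1/p)$ of the characters of $T(\mathbb F_p)$ are in general position. By [DL, 6.8, 7.1, 8.3], each such character gives an irreducible cuspidal representation of dimension $|G(\mathbb F_p)|_{p'}/|T(\mathbb F_p)|$, and at most $w$ characters give the same one. Their Plancherel measure is at least $(1-O(1/p))/w$.

Suppose $k\ge2$. The last congruence layer is a normal subgroup isomorphic to $\mathfrak g(\mathbb F_p)$. Identify its characters with $\mathfrak g(\mathbb F_p)$ by the Killing form. A character $Y$ is trivial on $\mathfrak u_P(\mathbb F_p)$ exactly when $Y\in\operatorname{Lie}P$. This fails for all conjugates of regular elements of $\operatorname{Lie}T$, which form a proportion at least $(1-O(1/p))/w$ of $\mathfrak g(\mathbb F_p)$. By Clifford theory, that proportion is the Plancherel measure of the representations lying over these characters.

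Enlarging $p_0$ completes the proof. ∎

**Proof of Theorem B.** Apply Proposition 6.2 with the smallest central idempotent $e$ that acts as the identity on $H^q$. By Lemmas 6.3 and 6.4,
$$|\operatorname{ht}(H^q)|\le C\kappa^{\omega(N)}I_N+CB_N.$$
Insert this in (5). Since $N\ge2^{\omega(N)}$, the error $N^{-\eta}$ is absorbed by enlarging $\kappa<1$. Finally, $\omega(N)\to\infty$ on a set of density one, by Hardy–Ramanujan. ∎

**Proof of Theorem C.** If $\omega(N_i)\to\infty$, apply Theorem B. Otherwise there is a prime $p$ such that $p^k\,\|\,N=N_i$ with $k\to\infty$. We construct a twist that is exactly acyclic.

Put $\mathfrak g_p=\mathfrak g(\mathbb Q_p)\cap M_n(\mathbb Z_p)$. The group $G$ has an anisotropic maximal torus over $\mathbb Q_p$ [PR, Thm. 6.21]. Pairing with a regular element of its Lie algebra gives a linear form $\ell:\mathfrak g_p\to\mathbb Z_p$ that is nonzero on the nilradical of every proper $\mathbb Q_p$-parabolic. The flag varieties are compact, so there is a fixed $j$ with $\ell(\mathfrak u_P\cap\mathfrak g_p)\not\subset p^j\mathbb Z_p$ for all $P$.

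Put $\Gamma'=\Gamma(N/p^j)$. For large $k$, the group $A=\Gamma'/\Gamma(N)$ is abelian of bounded order, and
$$\psi(\gamma)=\exp\big(2\pi i\,\ell(p^{j-k}\log\gamma)/p^j\big)$$
is a character of $A$. It is nontrivial on every $\Gamma'\cap U_P$. To see this, take an integral $Y\in\mathfrak u_P$ with $\ell(Y)\notin p^j\mathbb Z_p$. Then evaluate $\psi$ on $\exp(ap^{k-j}Y)$, with $a$ prime to $p$ and sufficiently divisible.

Let $\Gamma'$ act on $\Lambda=\mathbb Z[e^{2\pi i/p^j}]$ through $\psi$. By Lemma 6.3 and Clifford theory, every character of $A$ in $H^q\otimes\mathbb C$ is trivial on some $\Gamma'\cap U_P$. So no Galois conjugate of $\psi$ occurs, and $H^*(\Gamma';V\otimes\Lambda)=0$. There are then no regulators, and Proposition 5.1 gives
$$\sum_q\log|H^q(\Gamma';M\otimes\Lambda)|\ge cI_N.$$

The Hochschild–Serre terms $H^s(A;H^q(\Gamma(N);M)\otimes\Lambda)$ are finite, and are killed by $|A|$ for $s>0$. For $s\le m$, the bar complex bounds their logarithmic orders by
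$$C\big(\log|H^q(\Gamma(N);M)_{\rm tors}|+b_q\big).$$
Since $b_q=o(I_N)$, the theorem follows. ∎

## 7. All levels for $\mathrm{SL}_3(\mathbb Z)$

Now $\Gamma=\mathrm{SL}_3(\mathbb Z)$, $I_N\asymp N^8$, and $V$ has highest weight $(a+b,b,0)$ with $a\ne b$. Applying the inverse-transpose automorphism if necessary, we may assume $a>b$. Put $k=a+b+3$.

We have $H^0=H^1=0$ [BMS, §16], and $\Gamma(N)$ has cohomological dimension $3$. So $\mathbb Q$ has a finitely generated projective $\mathbb Q\Gamma$-resolution of length $3$, in which every $3$-cochain is a cocycle. Comparing it with our free resolution shows that $H^3$ is spanned by integral cocycles of bounded norm. Hence $\operatorname{ht}(H^3)\le Cb_3$.

By (5) and Propositions 3.3 and 6.2(a), Theorem A therefore reduces to
$$\operatorname{ht}(H^2)\le CB_N.\tag{6}$$
We will show that modular symbols of polynomial size span almost all of $H^2$.

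### 7.1 The dimension of $H^2$

Let $\Gamma_2(N)\subset\mathrm{SL}_2(\mathbb Z)$ be the principal congruence subgroup, and let $S_k$ be its space of cusp forms of weight $k$. Let $\nu\le N^3$ be the number of $\Gamma(N)$-orbits of lines in $\mathbb Q^3$. This is also the number of orbits of planes. Each stabilizer is isomorphic to $\mathbb Z^2\rtimes\Gamma_2(N)$.

We use Kostant's theorem for the two maximal parabolics. As $\mathrm{SL}_2$-modules, the two spaces $H^0(\mathfrak u_P;V^*)$ are $\operatorname{Sym}^a$ and $\operatorname{Sym}^b$, and both spaces $H^1(\mathfrak u_P;V^*)$ are $\operatorname{Sym}^{k-2}$.

**Lemma 7.1.** $b_2\le2\nu\dim S_k+O(N^3)$.

*Proof.* The Euler characteristic of $\Gamma(N)$ is zero. So, by Proposition 4.1 and Poincaré duality,
$$b_2=b_3\le\dim H^3(\partial_N;V)=\dim H^1(\partial_N;V^*).$$
Let $x=-\chi(\Gamma_2(N))$, and let $s$ be the number of cusps of $\Gamma_2(N)$. There are $\nu s$ orbits of Borel subgroups $B$, and each has $\dim H^0(\mathfrak u_B;V^*)=1$. By (3), the last dimension is at most $\nu s+\dim\ker\rho$, where
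$$\rho:\bigoplus_{P\text{ maximal}}H^1(\Gamma(N)\cap P;V^*)\to\bigoplus_BH^1(\mathfrak u_B;V^*)$$
and the sums run over orbits.

By Hochschild–Serre, each summand on the left is $H^1(\Gamma_2(N);H^0(\mathfrak u_P;V^*))$. So the source has dimension $\nu(k-1)x+O(\nu)$.

By Kostant's theorem, each summand on the right is a sum of two weight lines. They are the images of the cusp groups $H^1(\mathbb Z;H^0(\mathfrak u_P;V^*))$ for the two maximal $P\supset B$. Restriction from $\Gamma_2(N)$ to its cusps has cokernel of dimension at most one. So $\operatorname{rank}\rho\ge2\nu s-2\nu$.

It follows that $b_2\le\nu((k-1)x-s)+O(\nu)$. Finally, $(k-1)x-s=2\dim S_k$ by Eichler–Shimura. ∎

### 7.2 Modular symbols of polynomial size

Embed $\mathrm{GL}_2$ in $\mathrm{SL}_3$ by $\ell\mapsto\operatorname{diag}(\ell,\det\ell^{-1})$. Let $X'=\mathrm{GL}_2^+(\mathbb R)o\cong\mathbb H^2\times\mathbb R$. By the branching rule, this $\mathrm{SL}_2$ fixes a nonzero vector $t\in M$, of weight $(b,b,a)$.

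For $v\in\mathbb Q^2$ put $n_v=\begin{pmatrix}1_2&v\\0&1\end{pmatrix}$. Take $\gamma\in\Gamma$, an integer $Q\ge1$, and $v\in Q^{-1}\mathbb Z^2$. Put $g=\gamma n_v$. Then
$$\Gamma_g=g\Gamma_2(QN)g^{-1}\subset\Gamma(N),$$
and the map $\Gamma_g\backslash gX'\to\Gamma(N)\backslash X$ is proper [As]. With the flat section $gt$, it defines a Borel–Moore class
$$\mathcal Z(\gamma,v,Q)\in H_3^{BM}(\Gamma(N)\backslash X;V)\cong H^2 .$$

**Lemma 7.2.** *A nonzero integer multiple of $\mathcal Z(\gamma,v,Q)$ is an integral class of norm at most $(QN)^C$.*

*Proof.* The vector $gt$ has denominator at most $CQ^C$. So it suffices to bound the norm of $\mathcal Z(\gamma,v,Q)$.

Let $\vartheta$ be a $\mathrm{GL}_2^+(\mathbb R)$-invariant Thom form of $X'$, supported within distance one of it. The class is represented by
$$\sum_{g'\in\Gamma(N)g/\Gamma_2(QN)}g'_*\vartheta\otimes g't .$$
By Lemma 2.2, it suffices to bound this form pointwise on $X_0$. Translating by $\Gamma$ only changes $\gamma$, so we may work on a fixed compact set.

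A term that is nonzero there has $g'=y\ell$, with $y$ bounded and $\ell\in\mathrm{GL}_2^+(\mathbb R)$. The matrix $g'E_{33}g'^{-1}=yE_{33}y^{-1}$ is bounded and has entries in $Q^{-1}\mathbb Z$. So it takes $O(Q^9)$ values. Two elements $g'$ with the same value differ on the right by an element of $\mathrm{GL}_2(\mathbb Z)$. Hence each value accounts for at most $2(QN)^3$ terms.

The last row of $g'^{-1}$ is a nonzero integer vector, and it equals $\det\ell$ times the last row of $y^{-1}$. So $\det\ell\ge c$, and $\|g't\|\le C(\det\ell)^{b-a}\le C$. ∎

### 7.3 Periods

For a line $w\subset\mathbb Q^3$, let $U_w$ be the unipotent radical of its stabilizer. Let $\mathrm{St}_w$ be the group of degree-zero divisors on the set of planes containing $w$.

The Steinberg module $\mathrm{St}$ is the group of $1$-cycles of the building. Sorting flags by their line embeds it in $\bigoplus_w\mathrm{St}_w$. By [BS] and Shapiro's lemma we get a map
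$$H^2\cong H_1(\Gamma(N);\mathrm{St}\otimes V)\longrightarrow\bigoplus_{w\bmod\Gamma(N)}H_1(\Gamma(N)_w;\mathrm{St}_w\otimes V).\tag{7}$$

For $w_0=\mathbb Qe_1$, identify $H_1(\mathfrak u_{w_0};V)$ with $\operatorname{Sym}^{k-2}\langle e_2,e_3\rangle$. Associate to $p_1e_2+p_2e_3$ the cusp $p_1/p_2$ and the polynomial $p_1-p_2z$. A pair $\phi,\phi'\in S_k$ then gives a $\Gamma_2(N)$-invariant functional on $\mathrm{St}_{w_0}\otimes H_1(\mathfrak u_{w_0};V)$:
$$((\alpha)-(\beta))\otimes p\longmapsto\int_\beta^\alpha\phi(z)p(z)\,dz+\overline{\phi'(z)}\,p(\bar z)\,d\bar z.\tag{8}$$
By Eichler–Shimura, these functionals form a space of dimension $2\dim S_k$. It is stable under the stabilizer of $w_0$ in $\Gamma$.

Let $\mathcal F$ be the space of $\Gamma(N)$-invariant families
$$\Phi=\big(\Phi_w:\mathrm{St}_w\otimes H_1(\mathfrak u_w;V)\to\mathbb C\big)_w$$
such that, for every $\gamma\in\Gamma$, the functional $(\gamma^{-1}\Phi)_{w_0}$ has the form (8) for some pair $\phi_\gamma,\phi'_\gamma$. Then $\dim\mathcal F=2\nu\dim S_k$. The pair depends only on $\gamma\bmod N$, and $\phi_{\gamma\delta}=\phi_\gamma|_k\delta$ for $\delta$ in the lower-right $\mathrm{SL}_2(\mathbb Z)$.

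Each $\Phi\in\mathcal F$ defines a functional $\langle\Phi,\cdot\rangle$ on $H^2$, as follows. View $\Phi_w$ as a map $\mathrm{St}_w\to H^1(\mathfrak u_w;V_{\mathbb C}^*)$. Using an $\mathrm{SL}_2$-equivariant section, lift it to a map $\tilde\Phi_w$ into the algebraic $1$-cocycles of $U_w$. Then
$$u\ell\longmapsto\big(\sigma\mapsto\tilde\Phi_w(\sigma)(u)\big)$$
is a $1$-cocycle on $U_w(\mathbb Q)\rtimes\Gamma_2(N)$, with values in $\operatorname{Hom}(\mathrm{St}_w,V_{\mathbb C}^*)$. Restrict these cocycles to $\Gamma(N)_w$ and pair them with (7).

We need two properties of this cocycle.

- Its class vanishes on the Levi factor $\Gamma_2(N)$, and hence on every $U_w(\mathbb Q)$-conjugate of it.
- If $u\in U_w(\mathbb Q)$ fixes $t'\in V$, its value on the cycle $[u]\otimes\sigma\otimes t'$ is $\Phi_w(\sigma\otimes[\log u\otimes t'])$.

Put $\sigma_0=(\langle e_1,e_2\rangle)-(\langle e_1,e_3\rangle)$, and for $g\in\mathrm{SL}_3(\mathbb Q)$ define
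$$\Psi(g)=\Phi_{gw_0}\big(g\sigma_0\otimes g[E_{12}\otimes t]\big).$$
This function is left invariant under $\Gamma(N)$. It is right invariant under $U_{w_0}(\mathbb Q)$ and under $\operatorname{diag}(-1,-1,1)$.

**Lemma 7.3.** *We have*
$$\langle\Phi,\mathcal Z(\gamma,v,Q)\rangle=\pm\tfrac12\sum_{h\in\mathrm{SL}_2(\mathbb Z/QN)}\Psi(\gamma n_vh).$$

*Proof.* Put $g=\gamma n_v$, $\xi=g\langle e_1,e_2\rangle$ and $w_*=g\mathbb Qe_3$.

The homology of $gX'$ relative to the preimage of a collar of infinity is concentrated in degree $2$. It is the group $\mathrm{St}(\xi)$ of degree-zero divisors on the lines in $\xi$. The divisor $(w)-(w')$ is represented by the flat associated with $w,w',w_*$.

By properness, $gX'\to X$ induces a map $\mathrm{St}(\xi)\to\mathrm{St}$ on relative homology. It sends this flat to the apartment class of $w,w',w_*$ [AR]. Up to one overall sign, the components of that apartment class are
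$$(\xi)-(w+w_*)\ \text{ at }w,\qquad(w'+w_*)-(\xi)\ \text{ at }w',\qquad(w+w_*)-(w'+w_*)\ \text{ at }w_*.$$
The class $\mathcal Z(\gamma,v,Q)$ is the image under this map, tensored with $gt$, of the fundamental class in $H_1(\Gamma_g;\mathrm{St}(\xi))$.

The component at $w_*$ pairs to zero with $\Phi$, because $\Gamma_g$ lies in a conjugate of the Levi factor of the stabilizer of $w_*$.

The other components factor through the group of all divisors on the lines in $\xi$, via $(w)\mapsto(\xi)-(w+w_*)$. In $H_1$ with those coefficients, the fundamental class becomes the sum of the boundary circles of the modular curve. The circle at the cusp $ghw_0$, for $h\in\mathrm{SL}_2(\mathbb Z)$, is $\exp(QN\operatorname{Ad}(gh)E_{12})$. It contributes $QN\,\Psi(gh)$. Each cusp corresponds to $2QN$ elements of $\mathrm{SL}_2(\mathbb Z/QN)$. ∎

**Lemma 7.4.** *Write $e(x)=e^{2\pi ix}$ and $\phi_\gamma(z)=\sum_{n\ge1}a_n(\gamma)e(nz/N)$. For $\gamma\in\Gamma$ and $x,y\in\mathbb Q$ there is an absolutely convergent expansion*
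$$\Psi(\gamma n_{(x,y)})=\sum_{n\ne0}c_n(\gamma)e(ny/N).$$
*For $n>0$ we have $c_n(\gamma)=C_0\,a_n(\gamma)(N/n)^{a+2}$, where $C_0\ne0$ is independent of $N$. The coefficients with $n<0$ are given by the analogous formula for $\overline{\phi'_\gamma}$.*

*Proof.* We first check that $[E_{12}\otimes t]\neq0$ in $H_1(\mathfrak u_{w_0};V)$. Otherwise there is $t'\in V$ with $E_{13}t'=t$ and $E_{12}t'=0$. We may take $t'$ of weight $(b-1,b,a+1)$. This has weight $-1$ for the upper $\mathrm{SL}_2$, and $E_{12}$ is injective on negative weights. That is a contradiction.

The class has weight $b-a-1$ for the lower $\mathrm{SL}_2$. So it is a nonzero multiple of $e_2^be_3^{a+1}$. Since $n_{(x,0)}\in U_{w_0}$, the value $\Psi(\gamma n_{(x,y)})$ is a fixed nonzero multiple of
$$\int_y^{i\infty}\phi_\gamma(z)(z-y)^{a+1}dz+\overline{\phi'_\gamma(z)}(\bar z-y)^{a+1}d\bar z .$$

Let $A=\max_\gamma\sup_z(\operatorname{Im}z)^{k/2}|\phi_\gamma(z)|$. Parseval's identity at height $N/T$ gives $\sum_{n\le 2T}|a_n(\gamma)|^2\le CA^2T^k$. Also
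$$\tfrac{k+1}2-(a+2)=\tfrac{b-a}2\le-\tfrac12 .$$
So, for $T\ge1$, Cauchy–Schwarz gives
$$\sum_{T\le n\le2T}|a_n(\gamma)|(N/n)^{a+2}\le CAN^{a+2}T^{-1/2}.\tag{9}$$
The analogous bound holds for $\phi'_\gamma$. We may therefore integrate term by term, which gives the stated coefficients. ∎

### 7.4 Small symbols detect every family

**Proposition 7.5.** *Let $D=N^{4a+44}$, with $N$ large. If $\Phi\in\mathcal F$ annihilates every $\mathcal Z(\gamma,v,Q)$ with $Q\le D$, then $\Phi=0$.*

*Proof.* Write $v=z/Q$ with $z\in\mathbb Z^2$, and let $r(h)$ be the second row of $h^{-1}$. Since $n_vh=hn_{h^{-1}v}$, Lemmas 7.3 and 7.4 give
$$\sum_{h\in\mathrm{SL}_2(\mathbb Z/QN)}\ \sum_{n\ne0}c_n(\gamma h)\,e\Big(\frac{n\,r(h)\cdot z}{QN}\Big)=0\qquad\text{for all }z.$$

Take the Fourier coefficient in $z\bmod QN$ at frequency $(0,Q)$. The row $r(h)$ is unimodular. So the contributing terms are those with $n=Qj$, $(j,N)=1$, and $r(h)\equiv(0,j^{-1})\bmod N$.

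For these terms, $h\bmod N$ equals $h_j=\operatorname{diag}(j^{-1},j,1)\in G_N$ times an element of $U_{w_0}(\mathbb Z/N)$. The number of such $h$ does not depend on $j$. Right invariance of $\Psi$ under $h_{-1}$ gives $c_{-n}(\gamma h_{-1})=c_n(\gamma)$, so the terms $j$ and $-j$ agree. Therefore
$$\sum_{j\ge1,\ (j,N)=1}c_{Qj}(\gamma h_j)=0\qquad(\gamma\in G_N,\ Q\le D).\tag{10}$$

Fix $n\le D$. Apply (10) to $(nd,\gamma h_d)$, multiply by the Möbius function of $d$, and sum over $d\le D/n$ prime to $N$. With $\tau$ the divisor function, this gives
$$|c_n(\gamma)|\le\sum_{j>D/n,\ (j,N)=1}\tau(j)\,|c_{nj}(\gamma h_j)|.$$
Put $C_n=\sum_{\gamma\in G_N}|c_n(\gamma)|$. Sum the last inequality over $n\le D$ and over $\gamma$, and use (9) dyadically:
$$\sum_{n\ge1}C_n\le2\sum_{l>D}\tau(l)^2C_l\le CAN^{a+10}D^{-1/4}=CA/N.$$

On the other hand, the set of forms $\phi_\gamma$ is stable under $\mathrm{SL}_2(\mathbb Z)$. So $A$ is attained, for some $\gamma$, at a point of imaginary part $y\ge1/2$. Since $k/2\le a+2$,
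$$A\le\sum_{n\ge1}|a_n(\gamma)|\,y^{k/2}e^{-2\pi ny/N}\le C\sum_{n\ge1}|a_n(\gamma)|(N/n)^{a+2}\le C\sum_{n\ge1}C_n .$$
Thus $A\le CA/N$, and so $A=0$. All $c_n$ with $n>0$ vanish. By the symmetry under $h_{-1}$, so do those with $n<0$. Hence $\Phi=0$. ∎

**Proof of Theorem A.** Let $\mathcal S\subset H^2$ be the span of the symbols with $Q\le D$. It is $G_N$-stable. Proposition 7.5 gives $\dim\mathcal S\ge2\nu\dim S_k$. So $\dim(H^2/\mathcal S)=O(N^3)$ by Lemma 7.1.

Let $e$ be the smallest central idempotent of $\mathbb Q[G_N]$ that acts as the identity on $H^2/\mathcal S$. Then
$$\dim e\mathbb Q[G_N]\le\big(\dim H^2/\mathcal S\big)^2=O(N^6)=O(B_N),\qquad H^2=eH^2+\mathcal S.$$
Proposition 6.2(b) gives $\operatorname{ht}(eH^2)\le CB_N$. Complete an integral basis of $eH^2$ to a rational basis of $H^2$, using at most $b_2$ of the integral classes from Lemma 7.2. Each has norm at most $N^C$. By Hadamard's inequality,
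$$\operatorname{ht}(H^2)\le CB_N+Cb_2\log N\le CB_N.$$
This is (6). ∎
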